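# Szemerédi's theorem with random differences and the structure of multiple correlation sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Select each positive integer $n$ independently with probability $u_n$, where $(u_n)$ is non-increasing and $nu_n\to\infty$. We prove that, almost surely, every set of positive upper density contains arbitrarily long arithmetic progressions whose common difference was selected, and that the corresponding multiple ergodic averages converge. This proves two conjectures of Frantzikinakis, Lesigne and Wierdl. We also obtain a structure theorem for multiple correlation sequences that holds at every integer, and show that Weyl's criterion alone characterizes jointly ergodic sequences.

## 1. Introduction

A *system* is an invertible measure-preserving transformation $T$ of a standard probability space, not necessarily ergodic. A *basic $k$-step nilsequence* is a sequence $F(g^nx)$ with $F$ continuous on a $k$-step nilmanifold. We write $e(t)=e^{2\pi it}$ and $\mathrm{Av}(a)=\lim_N\frac1N\sum_{n=1}^Na(n)$.

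### Previous work

Bergelson, Host and Kra [BHK] showed that a multiple correlation sequence of an ergodic system,
$$C(n)=\int f_0\cdot T^nf_1\cdots T^{kn}f_k\,d\mu, \tag{1}$$
is a nilsequence plus a sequence tending to zero in density. This gives no information along sparse sets.

Frantzikinakis [Fr16, Problem 1] asked whether $C$ is a uniform limit of integral combinations of *generalized* nilsequences, in which $F$ is only Riemann integrable. That problem is the starting point of Shalom [Sh], who treats a non-commutative two-variable variant. Briët and Green [BGr] showed that continuous $F$ do not suffice.

A main motivation for the problem is Szemerédi's theorem with random differences. Let $R$ contain each $n\in\mathbb N$ independently with probability $u_n$, with $(u_n)$ non-increasing. Frantzikinakis, Lesigne and Wierdl [FLW16, §§2.1–2.2] conjectured that $nu_n\to\infty$ implies both conclusions of Theorem A below. The case $k=1$ is classical, and both conclusions fail for $u_n=1/n$ (see [FLW16, §2]).

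For $k\ge2$ and $u_n=n^{-b}$, the following ranges were known.

- Both conclusions hold for $b<2^{1-k}$ [Ch, FLW12] and for $b<1/(k+1)$ [FLW16].
- Conclusion (i) holds for $b<2/(k+1)$ [BDG, BGo, BC].
- For large $k$, conclusion (i) holds for $b<c/\log\log k$ [Da].

Thus even three-term progressions required $b<2/3$.

### New results

**Theorem A.** Suppose $(u_n)$ is non-increasing and $\sum_{n\le N}u_n/\log N\to\infty$, as holds when $nu_n\to\infty$. Almost surely, $R=\{r_1<r_2<\cdots\}$ has the following properties for every $k$.

(i) Every set of integers of positive upper Banach density contains a progression $x,x+r,\dots,x+kr$ with $r\in R$.

(ii) For every system and all bounded $f_i$, the averages $\frac1N\sum_{n\le N}\prod_{i=1}^kT^{ir_n}f_i$ converge in $L^2$ to the same limit as $\frac1N\sum_{n\le N}\prod_{i=1}^kT^{in}f_i$.

Non-invertible systems are covered by passing to natural extensions. Randomness enters only through the next criterion.

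**Theorem B.** Let $(r_n)$ be any integer sequence such that $\frac1N\sum_{n\le N}\psi(r_n)\to\mathrm{Av}(\psi)$ for every basic $k$-step nilsequence $\psi$. Then (i) and (ii) hold for this $k$.

Let $\mathcal N_k$ be the space of real sequences $\int\psi_s(n)\,d\sigma(s)$, where $\sigma$ is a finite measure and $(\psi_s)$ is a measurable, uniformly bounded family of basic $k$-step nilsequences.

**Theorem C.** Let $C$ be given by (1), for an ergodic system and bounded real $f_i$. For every $\varepsilon>0$ there are $\psi_-,\psi_+\in\mathcal N_k$ with
$$\psi_-(n)\le C(n)\le\psi_+(n)\quad\text{for every }n\in\mathbb Z,\qquad \mathrm{Av}(\psi_+-\psi_-)<\varepsilon.$$

Riemann integrable functions are those that can be squeezed in this way between continuous ones. So Theorem C is Frantzikinakis's proposed description with integration and squeezing performed in the opposite order. By [BGr], $\psi_+-\psi_-$ cannot in general be made uniformly small.

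**Theorem D.** For $a_1,\dots,a_k:\mathbb N\to\mathbb Z$ the following are equivalent.

(a) In every ergodic system, $\frac1N\sum_{n\le N}\prod_iT^{a_i(n)}f_i\to\prod_i\int f_i\,d\mu$ in $L^2$ for all bounded $f_i$.

(b) $\frac1N\sum_{n\le N}e(\sum_ia_i(n)\theta_i)\to0$ for every nonzero $\theta\in\mathbb T^k$.

Frantzikinakis [Fr21] proved that (a) is equivalent to (b) together with Host–Kra seminorm estimates. Theorem D shows that those estimates follow from (b).

All four theorems rest on the next one. A *mean* $\mathbb M$ on $\mathbb Z^{k+1}$ is a positive normalized linear functional on bounded functions of $\mathbf n=(n_0,\dots,n_k)$. Call it *pairwise ergodic* if there is a finite set $\Theta\subset\mathbb T$ such that $\mathbb M\,\widehat\sigma(n_i-n_j)=0$ for all $i\ne j$ and all finite measures $\sigma$ on $\mathbb T\setminus\Theta$.

**Theorem E.** Let $\mathbb M$ be pairwise ergodic and let $W\to B$ be a weakly mixing extension. For all $f_0,\dots,f_k\in L^\infty(W)$,
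$$\mathbb M\,\Big\|\mathbb E\Big(\prod_iT^{n_i}f_i\,\Big|\,B\Big)-\prod_iT^{n_i}\mathbb E(f_i\mid B)\Big\|_1=0.$$

**Scope.** The results concern a single transformation and give no rates. They do not determine the threshold in the single-scale problem, where $R\subset[1,N]$ has constant selection probability. They also do not settle Problem 1 of [Fr16] as literally posed.

**Method and credit.** The outline of the proof of Theorem E is shared with OpenAI's solution of Rokhlin's multiple mixing problem [OA]. One takes a least failing order, passes to a sated extension in the sense of Austin [Au], and extracts countable groups of unimodular functions. The theorem of [OA] concerns mixing systems and is not used here. We must work over an arbitrary base with only weak mixing, and we use no entropy. The final algebraic step follows the method of associated primes and valuations in [Sc].

## 2. Setting up the proof of Theorem E

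We identify factors with invariant $\sigma$-algebras and write $\mu_b$ for conditional measures. An extension $W\to B$ is *weakly mixing* if every invariant function on $W\times_BW$ is $B$-measurable. We then call $W/B$ a *pair*. A pair $W'/B'$ *extends* $W/B$ if $W$ is a factor of $W'$, $B\subset B'$, and $W$ is independent of $B'$ over $B$.

We use these standard facts of Furstenberg–Zimmer theory, which do not require ergodicity (see [Fu] and [KL, Chapter 3]).

- **(F1)** Every factor $V$ of $W$ lies in a factor $\overline V$ such that $\overline V\to V$ is distal and $W\to\overline V$ is weakly mixing.
- **(F2)** Inside any system, a weakly mixing extension and a distal extension of the same factor are independent over that factor.
- **(F3)** Base changes, relative products and inverse limits of pairs are pairs.

### 2.1 Normalization and induction

Choose a finitely supported probability measure $\tau$ on $\mathbb Z$ with $\tau(0)>0$ and $\widehat\tau=0$ on $\Theta\setminus\{0\}$. Add independent $\tau$-distributed shifts to the $n_i$. The resulting mean dominates a positive multiple of $\mathbb M$, so it suffices to treat it. We may therefore assume $\mathbb M\,\widehat\sigma(n_i-n_j)=\sigma(\{0\})$ for every $\sigma$. By the spectral theorem,
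$$\mathbb M\,\langle U^{n_i-n_j}x,y\rangle=\langle\Pi x,y\rangle\qquad(i\neq j) \tag{2}$$
for every unitary $U$, where $\Pi$ projects onto the invariant vectors. After a common translation we also assume $n_0=0$.

Let $k=1$ and $\mathbb E(f_1\mid B)=0$. Then
$$\|\mathbb E(f_0T^nf_1\mid B)\|_2^2=\int_{W\times_BW}(f_0\otimes\bar f_0)\,T^n(f_1\otimes\bar f_1),$$
so (2) gives the theorem. **Until the end of Section 4, $k\ge2$ and Theorem E is assumed for at most $k$ functions.** Put $I=\{0,\dots,k\}$.

### 2.2 The limit space of a pair

Take compact metric models of $W$ and $B$. Let $\kappa_{\mathbf n,b}$ be the image of $\mu_b$ under $w\mapsto(T^{n_i}w)_{i\in I}$, and set
$$\omega_{\mathbf n}(b)=\big((T^{n_i}b)_i,\kappa_{\mathbf n,b}\big)\in\Omega:=B^I\times\mathrm{Prob}(W^I).$$
Define an invariant probability measure $\mathbb P$ on $\Omega$ by
$$\int\Phi\,d\mathbb P=\mathbb M\int\Phi(\omega_{\mathbf n}(b))\,d\mu(b),\qquad\Phi\in C(\Omega). \tag{3}$$

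Write $\omega=(b_0,\dots,b_k,\kappa)$. The joint law of $b_i$ and the $i$th marginal of $\kappa$ does not depend on $\mathbf n$. Hence this marginal is almost surely $\mu_{b_i}$. By $L^1$ approximation, (3) also holds when $\Phi$ is a continuous function of finitely many quantities $g(b_i)$ and $\kappa(f_0\otimes\cdots\otimes f_k)$, with $g,f_i$ bounded and measurable. In particular, an extension of pairs induces a factor map of limit spaces.

By the induction hypothesis, *any $k$ coordinates are independent under $\kappa$*, almost surely. By Cauchy–Schwarz, $\kappa(f_0\otimes\cdots\otimes f_k)$ is therefore a bounded multilinear form on $\prod_iL^2(\mu_{b_i})$. Theorem E asserts that $\kappa$ is almost surely the product measure.

### 2.3 Sated pairs

A factor $V$ with $B\subset V\subset W$ is *split* in $W/B$ if
$$\mathbb M\,\big\|\mathbb E\big(\textstyle\prod_iT^{n_i}f_i\mid B\big)\big\|_1=0$$
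whenever one $f_i$ is $V$-measurable and another is orthogonal to $L^2(V)$. Equivalently, $\kappa(\bigotimes f_i)=0$ almost surely for such functions. A split factor remains split if the base is made smaller.

**Lemma 1.** Consider a class of pairs and extensions that is closed under composition and sequential inverse limits. Every pair in the class has an extension $W/B$ that is *sated*: $W\vee B'$ is split in every further extension $W'/B'$ in the class.

*Proof.* For a pair $W/B$, a function $f\in L^2(W)$ and an extension $W'/B'$, define
$$\mathcal E_i(f;W'/B')=\int\big\|\mathbb E_{\kappa'}\big(f(w_i)\mid w'_j,\ j\ne i\big)\big\|_{L^2(\kappa')}^2\,d\mathbb P'.$$
This energy does not decrease under extension. Its square root is a seminorm bounded by $\|f\|_2$.

Build a sequence of extensions whose $r$th step brings one energy within $1/r$ of its supremum over extensions of the current stage. Treat infinitely often each $i$ and each member of a countable dense subset of $L^2$ of each stage. In the inverse limit $W/B$, no extension increases any energy.

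By Pythagoras, in any extension $\mathbb E_{\kappa'}(f(w_i)\mid w'_j,\ j\ne i)$ depends only on the $w_j$ with $j\neq i$. These $k$ coordinates $w'_j$ are independent under $\kappa'$, so $W\vee B'$ is split. ∎

### 2.4 Bundles

A *bundle* $\Gamma$ over a system $B$ is a measurable field of countable abelian groups $\Gamma_b$ with measurable isomorphisms $T:\Gamma_b\to\Gamma_{Tb}$. Its total space carries the invariant measure $\mu\times$counting. Sub-bundles are always assumed invariant.

Call $\Gamma$ *aperiodic* if every invariant set of finite measure lies in the zero section, up to null sets. It is equivalent to require this of invariant sets with finite fibres. The dual groups, with their Haar measures, form an extension $\widehat\Gamma\to B$. Fibrewise Fourier expansion shows that it is weakly mixing exactly when $\Gamma$ is aperiodic.

For a section $v$, put $v^{[n]}(b)=T^{-n}(v(T^nb))\in\Gamma_b$. Consider the condition
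$$\mathbb M\,\mu\Big\{b:\ \sum_{i\in I}v_i^{[n_i]}(b)=0,\quad v_0(b)\ne0\Big\}>0. \tag{4}$$
The induction step consists of two propositions.

**Proposition 2.** If Theorem E fails for $k$, some aperiodic bundle has sections satisfying (4).

**Proposition 3.** No aperiodic bundle has sections satisfying (4).

## 3. Proof of Proposition 2

Let $\Lambda$ be a bounded multilinear form on Hilbert spaces $H_0,\dots,H_k$. Given $f_0,\dots,f_k$, define $f_i^\vee\in H_i$ by
$$\Lambda(f_0,\dots,f_{i-1},\,\cdot\,,f_{i+1},\dots,f_k)=\langle\,\cdot\,,f_i^\vee\rangle.$$
This vector does not depend on $f_i$. The *support* $S_i$ is the closed span of all such vectors. A tuple of bounded operators $(A_i)$ is *balanced* if $\Lambda(f_0,\dots,A_if_i,\dots,f_k)$ never depends on $i$. The next lemma is the Eckmann–Hilton argument.

**Lemma 4.** If $(A_i)$ and $(A_i')$ are balanced, then $A_i^*$ and $A_i'^*$ preserve $S_i$ and commute on it.

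*Proof.* Take $i=0$. The space $S_0^\perp$ consists of those $f$ with $\Lambda(f,\cdot,\dots,\cdot)=0$, so $A_0$ and $A_0'$ preserve it. Both $\Lambda(A_0A_0'f_0,f_1,f_2,\dots)$ and $\Lambda(A_0'A_0f_0,f_1,f_2,\dots)$ equal $\Lambda(f_0,A_1f_1,A_2'f_2,\dots)$. So the commutator maps into $S_0^\perp$. Now take adjoints. ∎

An extension of a counterexample is a counterexample. So let $W/B$ be a counterexample that is sated in the class of all pairs.

**Step 1: three pairwise independent factors.** Let $W^*=\Omega\times W^I$, with measure $\int\delta_\omega\times\kappa\,d\mathbb P$. Let $C=\overline\Omega$ inside $W^*$, so that $W^*/C$ is a pair.

Any $k$ of the coordinates $w_j$ generate a weakly mixing extension of $\Omega$, by (F3). By (F2), they remain independent given $C$, with laws $\mu_{b_j}$. Put
$$V_j=C\vee\sigma(w_j),\qquad U=\overline{V_2\vee\cdots\vee V_k}.$$
Applying (F2) over $V_2\vee\dots\vee V_k$ shows that each of $V_0,V_1$ is independent of $U$ over $C$. Thus $V_0,V_1,U$ are pairwise independent over $C$.

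The pair $W^*/C$ extends $W/B$ through $w_0$, and $W^*/U$ extends $W/B$ through $w_1$. Hence $V_0$ and $V_1\vee U$ are both split in $W^*/C$.

**Step 2: product functions.** Fix a typical point $(c_0,\dots,c_k,\kappa^*)$ of the limit space of $W^*/C$. Let $\Lambda$ be the form defined by $\kappa^*$ on the spaces $H_i=L^2(\mu_{c_i})$, with supports $S_i$. Let $P_i$ and $Q_i$ be conditional expectation onto $V_0$ and $V_1\vee U$ in $H_i$. Both tuples are balanced, by Step 1.

Write $Q_iH_i=H_i'\otimes H_i''$, corresponding to $V_1$ and $U$. These are invariant factors independent over $C$, so (3) gives
$$\Lambda(f_0g_0,\dots,f_kg_k)=\Lambda'(f_0,\dots,f_k)\,\Lambda''(g_0,\dots,g_k) \tag{5}$$
for $f_i\in H_i'$ and $g_i\in H_i''$. Here $\Lambda',\Lambda''$ are the restrictions of $\Lambda$. Let $S_i',S_i''$ be their supports. Then $Q_iS_i=S_i'\otimes S_i''$, and $P_i$ preserves this space by Lemma 4.

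For $g,g'\in H_i''$, define an operator $A_{g,g'}$ on $H_i'$ by
$$\langle A_{g,g'}f,f'\rangle=\langle P_i(fg),f'g'\rangle.$$
Its adjoint is $A_{g',g}$. It is compact, because $V_0$ and $V_1$ are independent and so $f\mapsto P_i(fg)$ has the square-integrable kernel $\mathbb E(g\mid V_0\vee V_1)$.

Fix $g_0,\dots,g_k$. Form $f_i^\vee$ and $g_i^\vee$ using $\Lambda'$ and $\Lambda''$. By (5) and the balance of $(Q_i)$,
$$\Lambda'(f_0,\dots,A_{g_i,g_i^\vee}f_i,\dots,f_k)=\langle P_i(f_ig_i),f_i^\vee g_i^\vee\rangle=\Lambda(f_0g_0,\dots,P_i(f_ig_i),\dots,f_kg_k).$$
The right side does not depend on $i$. So $(A_{g_i,g_i^\vee})_i$ is balanced for $\Lambda'$.

By Lemma 4 and density, the operators $A_{g,g'}$ with $g,g'\in S_i''$ form a commuting, adjoint-closed family of compact operators on $S_i'$. Choose an orthonormal basis $(\chi_\alpha)$ of joint eigenvectors. Then $P_i$ preserves each space $\chi_\alpha\otimes S_i''$. We conclude:

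> $P_iQ_iS_i$ is the closed span of $V_0$-measurable products $\chi g$ lying in it, with $\chi\in H_i'$ and $g\in H_i''$.

For a nonzero such product, pairwise independence gives
$$|\chi|^2\|g\|_2^2=\mathbb E(|\chi g|^2\mid V_1)=\|\chi g\|_2^2.$$
So $|\chi|$ is constant, and likewise $|g|$.

**Step 3: with positive probability, $P_0Q_0S_0$ contains a nonconstant function.** For $\omega\in\Omega$, let $S^\circ(\omega)\subset L^2(\mu_{b_0})$ be the mean-zero part of the zeroth support of $\kappa$. It vanishes exactly when $\kappa$ is the product measure.

The extension through $w_0$ maps our point $(c_0,\dots,c_k,\kappa^*)$ to some $\omega'\in\Omega$. Since $V_0$ is split, $P_0S_0=\mathbb C\oplus S^\circ(\omega')$, viewed as functions of $w_0$. Also $P_0Q_0S_0=Q_0P_0S_0$. If the claim fails, then $Q_0$ almost surely annihilates $S^\circ(\omega')$.

The points $c_0$ and $\omega'$ lie over the same $b\in B$, and they are conditionally independent given $b$. Indeed, for fixed $\mathbf n$, the point $\omega'$ is a function of $b$, while $c_0$ does not involve $\mathbf n$ because $n_0=0$.

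Fix typical $b$ and $\omega'$, and take $f\in S^\circ(\omega')$. For almost every $c$ over $b$, the function $f(w_0)$ is $\mu_c$-orthogonal to all functions of $w_1,\dots,w_k$. Integrating over $c$ given $\omega$ shows that $f\perp S^\circ(\omega)$ for almost every $\omega$ over $b$.

So two independent samples of $S^\circ$ over $b$ are almost surely orthogonal. The average of the corresponding projections is then a positive operator whose square is zero. Hence $S^\circ=0$ almost surely, contrary to the choice of $W/B$.

**Step 4: the bundle.** Call a unimodular $V_1$-measurable $\chi\in L^2(\mu_c)$ a *character at $c$* if $\chi g$ is $V_0$-measurable for some unimodular $U$-measurable $g$. Characters form a group. By independence of $V_0$ and $U$, the function $g$ is determined by $\chi$ up to a scalar.

We have $g\int\chi=\mathbb E(\chi g\mid U)=\int\chi g$. If $\int\chi\neq0$, then $g$ is constant. In that case $\chi$ is measurable for both $V_0$ and $V_1$, so it is constant too. Thus non-proportional characters are orthogonal.

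The group $\Gamma_c$ of characters modulo scalars is therefore countable. The Lusin–Novikov theorem, applied to the Borel set of triples $(c,[\chi],[g])$, shows that these groups form a bundle over $C$.

This bundle is aperiodic. An invariant family of finite sets of nontrivial classes would give the invariant function $\sum\chi\otimes\bar\chi$ on $W^*\times_CW^*$, which is nonzero and has zero conditional expectation on $C$.

By Steps 2 and 3, with positive probability $P_0Q_0S_0$ contains a nonconstant product $\chi_0g_0$. Then $\chi_0$ is nonconstant, and $\Lambda(\chi_0g_0,F_1,\dots,F_k)\ne0$ for some $F_i\in S_i$. By balance we may replace each $F_i$ by $P_iQ_iF_i$, and then by a product from Step 2. Now (5) gives characters with $\Lambda'(\chi_0,\dots,\chi_k)\ne0$.

By countability, this happens with positive probability for some fixed measurable sections $\chi_i$. Put $v_i=[\chi_i]$. Then $|\mathbb E(\prod T^{n_i}\chi_i\mid C)|$ is the indicator of $\sum v_i^{[n_i]}=0$. So (3) gives (4). ∎

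## 4. Proof of Proposition 3

We begin with the algebraic fact that will give the contradiction.

**Lemma 5.** Let $A$ be a finitely generated abelian group, and let $c:\mathbb Z\to A$ be such that $c(n+m)^{-1}c(n)c(m)$ takes finitely many values. Let $w_0,\dots,w_k$ be elements of a $\mathbb Z[A]$-module, not all zero. Suppose
$$\sum_ic(n_i)^{-1}w_i=0$$
along a sequence of tuples with $\min_{i\ne j}|n_i-n_j|\to\infty$. Then $\{c(n)w:n\in\mathbb Z\}$ is finite for some nonzero $w$ in the module.

*Proof.* Let $M$ be the module generated by the $w_i$. Choose an associated prime $\mathfrak p=\mathrm{Ann}(w)$, and let $\mathbb K$ be the fraction field of $\mathbb Z[A]/\mathfrak p$. By Nakayama's lemma $M\otimes\mathbb K\ne0$, so there is a nonzero module map $M\to\mathbb K$. We obtain
$$\sum_iz_iu(n_i)^{-1}=0,$$
where $u(n)$ is the image of $c(n)$ and the $z_i\in\mathbb K$ are not all zero.

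For any absolute value on $\mathbb K$, the function $\log|u(n)|$ is additive up to bounded error. So it equals $\lambda n+O(1)$. If $\lambda\ne0$, one term of the sum eventually dominates the rest, which is impossible. Hence $\log|u(n)|$ is bounded for every absolute value.

Let $G\le\mathbb K^\times$ be the image of $A$, and let $G_0$ consist of its elements algebraic over the prime field. Every transcendental element has nonzero value under some discrete valuation trivial on the prime field. Since $G$ has finite rank, finitely many such valuations have common kernel $G_0$. So the $u(n)$ lie in finitely many cosets of $G_0$.

In positive characteristic $G_0$ is finite. In characteristic zero it consists of $S$-units of a number field, for a finite set of places $S$ containing the archimedean ones. These absolute values extend to $\mathbb K$, and only finitely many $S$-units have logarithms in a given bounded range at all of them.

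In both cases $\{u(n)\}$ is finite, and hence so is $\{c(n)w\}$. ∎

Suppose now that an aperiodic bundle $\Gamma$ over $B$ satisfies (4). Apply Lemma 1 to the duals of aperiodic bundles, where an extension means a base change followed by an embedding in a larger aperiodic bundle. We may thus assume $\Gamma$ is sated in this class.

Given sections of a bundle, a *relation* is a point $(\mathbf n,b)$ at which $\sum v_i^{[n_i]}(b)=0$. The summands are its *terms*. A property holds for *almost all relations* if, for every choice of sections, the relations lacking it have $\mathbb M\mu$-measure zero. The induction hypothesis, applied to the dual pair, gives:

> **(R)** In an aperiodic bundle, almost all relations with one zero term have all terms zero.

Call a sub-bundle *split* if almost all relations with one term in it have all terms in it. Satedness implies that the pullback of $\Gamma$ is split in every aperiodic bundle containing it. Splitness survives base change, because off a set of small measure a new section agrees piecewise with finitely many old ones.

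**Step 1: a random partial isomorphism.** Let $\Omega$ be the limit space of $\widehat\Gamma/B$. By (2), $(b_0,b_1)$ has law $\mu\times_{\mathcal I}\mu$, where $\mathcal I$ is the invariant $\sigma$-algebra. By (3), the Fourier coefficients of $\kappa$ are $0$ or $1$. Put
$$R_\omega=\Big\{(\gamma_i)\in\prod_i\Gamma_{b_i}:\ \kappa\big(\textstyle\bigotimes_i\gamma_i\big)=1\Big\}.$$
This is a subgroup. An element with one zero coordinate is zero, since any $k$ coordinates are independent. So the projection of $R_\omega$ to $\Gamma_{b_0}\oplus\Gamma_{b_1}$ meets both summands trivially.

By exhaustion, enlarge this projection to a maximal sub-bundle $N$ over $\Omega$ meeting both summands trivially. Then $N$ is the graph of an isomorphism $\psi_\omega$ from a subgroup of $\Gamma_{b_0}$ to a subgroup of $\Gamma_{b_1}$.

Both summands embed in $(\Gamma_{b_0}\oplus\Gamma_{b_1})/N$. The essential union of the invariant sets with finite fibres in this quotient is a sub-bundle. It meets both summands trivially, so it is zero by maximality of $N$. Thus the quotient is aperiodic, and both summands are split in it. Their intersection corresponds to the domain of $\psi$ in one summand and to its range in the other. Hence the domain and range of $\psi$ are split.

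Call an equivariant partial isomorphism between aperiodic bundles *good* if its domain and range are split. It maps relations with all terms in its domain to relations. Consequently inverses and compositions of good maps are good. If $w$ is a good map from a bundle to itself, its fixed subgroup is split: apply $w-1$ to a relation and use (R).

**Step 2: words and classes.** Form a system $Y$ as follows. Choose an ergodic component of $B$, and then independent points $b^0,b^1,\dots$ from it. For all $s\ne t$, all $h,h'\in\mathbb Z$ and all $r\in\mathbb N$, independently sample $\omega$ from $\mathbb P$ conditioned on
$$b_0=T^hb^s,\qquad b_1=T^{h'}b^t.$$
Let $T$ act diagonally. Each sample gives a *generator* $T^{-h'}\psi_\omega T^h$, a partial isomorphism from $\Gamma_{b^s}$ to $\Gamma_{b^t}$.

A *word* is a composable product of generators and their inverses. A *loop at $s$* is a word from $s$ to $s$. There are countably many words, and each defines a good map over $Y$.

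Given $(b^s,b^t)$, each word from $s$ to $t$ has infinitely many conditionally independent copies, obtained by using fresh intermediate vertices and fresh values of $r$. This yields a zero–one law, valid also for $s=t$:

> **(Z)** Given $(b^s,b^t)$, the event that some word from $s$ to $t$ defines a map with a prescribed property has probability $0$ or $1$.

Write $\gamma\sim\gamma'$ in $\Gamma_{b^s}$ if they are fixed by exactly the same loops at $s$. By (Z), this equivalence relation depends only on $b^s$. It is $T$-equivariant. We call its equivalence classes simply *classes*. Almost surely:

- A word $w$ defined at $\gamma$ is defined on the whole class of $\gamma$. (Use the loop $w^{-1}w$.)
- It maps this class onto a class. (Conjugate loops by $w$.)
- Two words $w,w'$ with the same endpoints that agree at $\gamma$ agree on its class. (Use $w^{-1}w'$.)

The restrictions of words to classes therefore form a groupoid, in which an arrow is determined by its value at one point. Apply (Z) to the properties "maps $\gamma$ to $\delta$ and $\gamma'$ to $\delta'$". It follows that the set $\mathcal G(b^s,b^t)$ of arrows from $s$ to $t$ depends only on $(b^s,b^t)$. Likewise, the group $L(b^s,E)$ of arrows from a class $E$ to itself depends only on $(b^s,E)$.

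Replacing $b^t$ by $Tb^t$ and reindexing the generators preserves the law of $Y$. Hence
$$\mathcal G(b,Tb')=T\circ\mathcal G(b,b')\quad\text{for almost every }(b,b'). \tag{6}$$

Call a class over $b$ *active* if it lies in the domain of $\psi_\omega$ with positive probability, given $b_0=b$.

**Step 3: relations lie in a single class.** Take the sections in (4). Let $E(b)$ be the class of $v_0(b)$, and let $\mathrm{Rel}_{\mathbf n}=\{b:\sum v_i^{[n_i]}(b)=0\}$.

Enumerate the loops at $0$. For $\gamma,\gamma'\in\Gamma_b$, let $p_r(\gamma,\gamma')$ be the probability, given $b^0=b$, that they are fixed by the same loops among the first $r$. This invariant kernel is an average of indicators of equivalence relations, so it is positive definite. It depends only on the two classes and decreases to $1_{\gamma\sim\gamma'}$. Since fixed subgroups are split,
$$\mathbb M\int_{\mathrm{Rel}_{\mathbf n}}\big(1-p_r(v_0,v_i^{[n_i]})\big)\,d\mu=0\quad\text{for all }r,i. \tag{7}$$

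Fix $i\ge1$. Apply the mean ergodic theorem in the direct integral of the Hilbert spaces defined by $p_r$. Along every section $\gamma$, the Cesàro averages of $p_r(\gamma,v_i^{[n]})$ converge in $L^2$ to $h_r(\gamma)$, where $h_r$ is an invariant function on $\Gamma$. By (2),
$$\mathbb M\int_Dp_r(v_0,v_i^{[n_i]})\,d\mu=\int_Dh_r(v_0)\,d\mu\quad\text{for measurable }D\subset B. \tag{8}$$
The $h_r$ are constant on classes and decrease to some $h\ge0$. Bonferroni's inequality gives
$$\sum_jh_r(\gamma_j)\le1+\sum_{j<j'}p_r(\gamma_j,\gamma_{j'}).$$
So the sum of $h$ over the classes in a fibre is at most $1$.

Given $\eta>0$, let $\mathcal A_b$ be the invariant family of at most $1/\eta$ classes on which $h>\eta$. By (7) and (8), letting $r\to\infty$, the relations with $E(b)\notin\mathcal A_b$ have measure at most $\eta$.

If $E(b)\in\mathcal A_b$ and $v_i^{[n]}(b)\notin E(b)$, then $p_r(v_0,v_i^{[n]})\le q_r(T^nb)$, where
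$$q_r(b)=\sum_{E\in\mathcal A_b,\ v_i(b)\notin E}p_r(E,v_i(b)).$$
Since $\int q_r\,d\mu\to0$, equation (7) shows that these relations have measure zero.

Finally, by (3), the relations with $E(b)$ inactive have measure
$$\mathbb P\big(E(b_0)\text{ is inactive and }(v_i(b_i))_i\in R_\omega\big)=0.$$

Do this for each $i$, with $\eta$ small, and keep one of the families $\mathcal A$. Let $A_{\mathbf n}$ be the set of $b\in\mathrm{Rel}_{\mathbf n}$ such that $v_0(b)\ne0$, all terms lie in $E(b)$, and $E(b)$ is an active member of $\mathcal A_b$. Then $\mathbb M\mu(A_{\mathbf n})>0$.

By (2) for the regular representation, $\mathbb M$ gives no mass to any bounded range of $n_i-n_j$. So $\mu(A_{\mathbf n})$ stays bounded below along a sequence of tuples whose gaps all tend to infinity. By Fatou's lemma, the upper limit along this sequence is positive on a positive-measure set of ergodic components.

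The mean $\mathbb M$ plays no further role. We restrict to a typical such component, so **$B$ is now ergodic**.

**Step 4: frames.** Let $E$ be an active class over a typical $b$. The set of $b'$ for which $\mathcal G(b,b')$ contains an arrow defined on $E$ has positive measure. It is invariant by (6), hence conull. By Fubini, we can fix a typical $b_*$ such that, for almost every $b$, each active class over $b$ is the image of a class over $b_*$.

For a class $E_*$ over $b_*$, put $L=L(b_*,E_*)$ and define the space of *frames*
$$\mathcal F=\{(b,j):\ j\in\mathcal G(b_*,b)\text{ has domain }E_*\},$$
with measure $\mu\times$counting. The group $\mathbb Z\times L$ acts on it by
$$(n,\ell)(b,j)=(T^nb,\ T^nj\ell^{-1}),$$
preserving the measure. The subgroup $L$ acts simply transitively on the frames over $b$ with a given image. In particular, $L^2(\mathcal F)$ is a multiple of the regular representation of $L$.

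Define
$$K\big((b,j),(b',j')\big)=\mathbb P(\psi_\omega\circ j=j'\mid b_0=b,\ b_1=b').$$
This kernel is invariant under the diagonal action. It takes values in $[0,1]$. Its integral in either variable is at most $1$, because $\psi_\omega$ is a partial bijection.

Thus $x\mapsto\xi_x=K(x,\cdot)$ is an equivariant map $\mathcal F\to L^2(\mathcal F)$. We have $\xi_x\ne0$ when the image of the frame $x$ is active. Schur's test gives $\int|\langle\xi_x,\xi\rangle|^2dx\le\|\xi\|^2$. Therefore
$$\{x:\|\xi_x-\xi\|<\|\xi\|/2\}\text{ has finite measure, for every }\xi\ne0. \tag{9}$$

For $\xi\neq0$, the coefficients $\langle\ell\xi,\xi\rangle$ vanish at infinity on $L$. So the stabilizer $L_\xi$ is finite, and there is a positive $\varepsilon(\xi)<\|\xi\|/20$ such that
$$\ell\in L,\quad \|\ell\xi-\xi\|<20\,\varepsilon(\xi)\quad\Longrightarrow\quad\ell\in L_\xi. \tag{10}$$
Countably many balls with centre $\xi$ and radius $\varepsilon(\xi)$ cover $L^2(\mathcal F)\setminus\{0\}$. There are also only countably many choices of $E_*$.

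We can therefore fix $E_*$, a vector $\xi\neq0$ with $\varepsilon=\varepsilon(\xi)$, a set $B'\subset B$, and measurable frames $x(b)=(b,j(b))$ for $b\in B'$, such that
$$j(b)E_*=E(b)\in\mathcal A_b,\qquad\|\xi_{x(b)}-\xi\|<\varepsilon,$$
and $\mu(A_{\mathbf n}\cap B')\ge\delta>0$ along a subsequence of our tuples.

**Step 5: an almost-homomorphism.** For $g\in\mathbb Z\times L$, put $|g|=\|g\xi-\xi\|$. This length is symmetric and subadditive.

The set $\{(b,E(b)):b\in B'\}$ has positive measure in the finite-measure system $\mathcal A$, so its return times are syndetic. For each return time $m$ there is $\ell\in L$ with $(m,\ell)x(b)=x(T^mb)$ on a set of positive measure. Then $|(m,\ell)|<2\varepsilon$.

Hence there is a constant $D$ such that, for every $n\in\mathbb Z$, we can choose
$$g(n)=(n',\ell(n)),\qquad|n-n'|\le D,\qquad|g(n)|<2\varepsilon.$$

By (10), the $g(n)$ normalize $L_\xi$ and their commutators lie in $L_\xi$. The elements $g(n+m)^{-1}g(n)g(m)$ have length below $6\varepsilon$ and bounded first coordinate. By (10) again, there are finitely many of them.

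So the $\ell(n)$ generate a finitely generated group with finite commutator subgroup. Each generator has finitely many conjugates, so the centre $A$ has finite index and is finitely generated. Write
$$\ell(n)=f(n)c(n),$$
with $c(n)\in A$ and $f(n)$ in a fixed finite set. Then $c(n+m)^{-1}c(n)c(m)$ takes finitely many values.

For $b\in B'$ we have $\|\xi_{g(n)x(b)}-\xi\|<3\varepsilon$. By (9) and the bound $|n-n'|\le D$, there is a set $\mathcal U\subset\mathcal F$ of finite measure with
$$\big(T^nb,\ T^nj(b)\ell(n)^{-1}\big)\in\mathcal U\quad\text{for all }n\text{ and almost all }b\in B'. \tag{11}$$

**Step 6: the contradiction.** Let $M$ be the group generated by $E_*$. Arrows are restrictions of partial group isomorphisms. So $L$ acts on $M$ by automorphisms, and every frame extends to an injective homomorphism on $M$.

For $b\in A_{\mathbf n}\cap B'$, put $y_i=j(b)^{-1}v_i^{[n_i]}(b)\in E_*$. Then $\sum y_i=0$ and $y_0\ne0$. By (11), $\ell(n_i)y_i\in Z_i(T^{n_i}b)$, where
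$$Z_i(b)=\{j^{-1}v_i(b):\ (b,j)\in\mathcal U,\ v_i(b)\in jE_*\}.$$
These sets are almost surely finite. Choose a finite $Z\subset E_*$ that contains each $Z_i(b)$ off a set of measure less than $\delta/(k+1)$.

For every tuple in our sequence, some $b\in A_{\mathbf n}\cap B'$ then has $\ell(n_i)y_i\in Z$ for all $i$. Along a further subsequence, the elements $w_i=c(n_i)y_i$ are constant. They satisfy $w_0\ne0$ and $\sum c(n_i)^{-1}w_i=0$.

Lemma 5 gives a nonzero $w\in M$ for which $F=\{\ell(n)w:n\in\mathbb Z\}$ is finite. By (11), the whole $T$-orbit of $\{(b,j(b)w):b\in B'\}$ lies in
$$\{(b,jy):\ (b,j)\in\mathcal U,\ y\in F\}.$$
So this orbit is an invariant set of finite positive measure disjoint from the zero section. This contradicts aperiodicity. Proposition 3 and Theorem E follow. ∎

## 5. Proofs of Theorems A–D

Theorem E handles weakly mixing extensions. Distal extensions are handled by a form of Furstenberg's relative unique ergodicity argument.

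**Proposition 6.** Let $X$ be ergodic, $J$ a finite set, and $\mathbb M$ a pairwise ergodic mean on $\mathbb Z^J$. Define a self-joining $\lambda$ by $\lambda(\bigotimes f_j)=\mathbb M\int\prod T^{n_j}f_j\,d\mu$. Let $\mathcal Z$ be a factor, and let $\lambda'$ be a self-joining that agrees with $\lambda$ on $\mathcal Z^J$. Suppose
$$\mathbb E_{\lambda'}\big(\textstyle\bigotimes_jf_j\mid\mathcal I\big)=0\quad\text{whenever some }\mathbb E(f_j\mid\mathcal Z)=0, \tag{12}$$
where $\mathcal I$ is the invariant $\sigma$-algebra of the diagonal action. Then $\lambda=\lambda'$.

*Proof.* By (12), $\lambda'$ is relatively independent over $Y^J$ for every factor $Y\supset\mathcal Z$. By Theorem E, $\lambda$ is relatively independent over $\overline{\mathcal Z}^{\,J}$. The factor $\overline{\mathcal Z}$ is reached from $\mathcal Z$ by isometric extensions and inverse limits. So it suffices to pass agreement from $Y^J$ to $(Y')^J$ when $Y'\to Y$ is isometric and $Y\supset\mathcal Z$.

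As an $L^\infty(Y)$-module, $L^2(Y')\ominus L^2(Y)$ is densely spanned by the components of bounded vector-valued functions $\phi$ of the following kind. The components are orthonormal conditionally on $Y$, and $T\phi=u\phi$ for a $Y$-measurable unitary matrix $u$.

Let each $\phi_j$ be such a function or the constant $1$, with at least one nonconstant. Put
$$\Phi=\textstyle\bigotimes_j\phi_j,\qquad\Psi=\mathbb E_\lambda(\Phi\mid Y^J).$$
Both transform by the same unitary cocycle. As the joinings agree on $Y^J$, the pointwise inner product $\langle\Phi,\Psi\rangle$ is an invariant function for $\lambda'$. By (12) and approximation of $\Psi$ by sums of products, it is also orthogonal to all invariant functions. Hence it vanishes.

Relative independence of $\lambda'$ now gives $\int|\Psi|^2=\int|\langle\Phi,\Psi\rangle|^2d\lambda'=0$. So $\Phi$ has zero conditional expectation on $Y^J$ under both joinings, as required. ∎

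We use the following results of Host and Kra [HK], for an ergodic system with uniformity seminorms $\|\cdot\|_{U^k}$.

- The limit $A(f)=\lim_N\frac1N\sum_{n\le N}\prod_{i=1}^kT^{in}f_i$ exists in $L^2$. If all $|f_i|\le1$, then $\|A(f)\|_2\le C_k\min_i\|f_i\|_{U^k}$.
- $\mathrm{Av}_h\|\bar f\,T^hf\|_{U^k}^{2^k}=\|f\|_{U^{k+1}}^{2^{k+1}}$.
- $\|f\|_{U^{k+1}}=0$ exactly when $\mathbb E(f\mid\mathcal Z_k)=0$, where the factor $\mathcal Z_k$ is an inverse limit of $k$-step nilsystems.

Consider the two self-joinings defined by
$$\int A(f)A(g)\,d\mu\qquad\text{and}\qquad\int f_0\,A(f)\,d\mu. \tag{13}$$
On $1$-bounded functions, each is bounded by $C_k$ times the $U^k$ seminorm of any one entry. For $f_0$, reverse the progression to see this. Since $\|\mathbb E(F\mid\mathcal I)\|_2^2=\mathrm{Av}_h\int\bar F\,T^hF$, both joinings satisfy (12) with $\mathcal Z=\mathcal Z_k$.

**Proof of Theorem B.** For (ii), ergodic decomposition and dominated convergence let us assume the system is ergodic. Write $A_N(f)=\frac1N\sum_{n\le N}\prod_iT^{ir_n}f_i$.

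For continuous functions on a $k$-step nilsystem, $n\mapsto\prod_if_i(T^{in}x)$ is a basic $k$-step nilsequence. The hypothesis and approximation therefore give $A_N(f)\to A(f)$ in $L^2$ when all $f_i$ are $\mathcal Z_k$-measurable.

Let $\mathbb M$ be any ultrafilter limit of the averages over $n,m\le N$ of the tuples
$$(r_n,2r_n,\dots,kr_n,\ r_m,2r_m,\dots,kr_m).$$
Apply the hypothesis to the sequences $e(n\theta)$. By dominated convergence, $\mathbb M$ is pairwise ergodic with $\Theta=\{\theta:k!\,\theta=0\}$.

Its joining agrees on $\mathcal Z_k^{2k}$ with the first joining in (13). By Proposition 6 they are equal. Thus $\|A_N(f)\|_2\to\|A(f)\|_2=0$ whenever some $\mathbb E(f_i\mid\mathcal Z_k)=0$. Multilinearity gives (ii).

By Furstenberg's multiple recurrence theorem [Fu], in any system
$$\mathrm{Av}_n\,\mu(E\cap T^{-n}E\cap\dots\cap T^{-kn}E)>0\quad\text{whenever }\mu(E)>0.$$
By (ii), the average along $(r_n)$ has the same positive value. The indices with $r_n=0$ have density zero. Furstenberg's correspondence principle now gives (i), with nonzero difference. ∎

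**Proof of Theorem A.** We use the known covering bound for nilsequences ([Fr09, Proposition 6.2] and [Al, Appendix], as stated in [BGr, §3]). Smooth nilsequences are uniformly dense among basic nilsequences. They form a countable union of classes, each of which can be covered, for every $\varepsilon>0$, by $N^{O(1)}$ balls of radius $\varepsilon$ in $\ell^\infty[1,N]$. The exponent depends only on the class and on $\varepsilon$.

Put $s_N=\sum_{n\le N}u_n$. For a fixed sequence with $|a(n)|\le2$ and $0<\varepsilon<1$, Bernstein's inequality gives
$$\Pr\Big(\Big|\sum_{n\le N}(1_R(n)-u_n)a(n)\Big|>\varepsilon s_N\Big)\le4\exp(-c\varepsilon^2s_N).$$
Since $s_N/\log N\to\infty$, a union bound and the Borel–Cantelli lemma show that almost surely
$$\frac1{s_N}\sum_{n\le N}(1_R(n)-u_n)\psi(n)\to0$$
simultaneously for all basic nilsequences $\psi$.

As $(u_n)$ is non-increasing, summation by parts gives $s_N^{-1}\sum_{n\le N}u_n\psi(n)\to\mathrm{Av}(\psi)$. Taking $\psi=1$ gives $|R\cap[1,N]|\sim s_N$. So the hypothesis of Theorem B holds almost surely for every $k$. ∎

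**Proof of Theorem C.** The functional $\mathrm{Av}$ is defined on $\mathcal N_k$, by dominated convergence. Let $\mathbb M$ be any mean on $\mathbb Z$ that agrees with $\mathrm{Av}$ on $\mathcal N_k$.

The space $\mathcal N_k$ contains the real and imaginary parts of Fourier transforms of measures. Hence the image of $\mathbb M$ under $n\mapsto(0,n,\dots,kn)$ is pairwise ergodic. The space $\mathcal N_k$ also contains the correlation sequences of real continuous functions on $k$-step nilsystems. So the resulting joining agrees on $\mathcal Z_k^{k+1}$ with the second joining in (13). Proposition 6 gives $\mathbb M(C)=\mathrm{Av}(C)$.

On bounded real sequences, define the sublinear functional
$$p(a)=\inf\{\mathrm{Av}(\psi):\ \psi\in\mathcal N_k,\ \psi\ge a\}.$$
By Hahn–Banach there is a linear functional $\mathbb M\le p$ with $\mathbb M(C)=p(C)$. Any linear functional below $p$ is a mean agreeing with $\mathrm{Av}$ on $\mathcal N_k$. Hence $p(C)=\mathrm{Av}(C)$. The same holds for $-C$, and the two equalities give $\psi_+$ and $\psi_-$. ∎

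**Proof of Theorem D.** Assume (b). Let $\mathbb M$ be any ultrafilter limit of the averages over $n,m\le N$ of
$$(a_1(n),\dots,a_k(n),\ a_1(m),\dots,a_k(m)).$$
By (b), it is pairwise ergodic. Testing on eigenfunctions shows that its joining agrees with $\lambda'=\mu^{\otimes2k}$ on the Kronecker factor. The product measure satisfies (12) for that factor. Proposition 6 gives
$$\Big\|\frac1N\sum_{n\le N}\prod_iT^{a_i(n)}f_i\Big\|_2^2\to\prod_i\Big|\int f_i\,d\mu\Big|^2.$$
Splitting each $f_i$ into its mean and a mean-zero part gives (a).

Conversely, apply (a) to the rotation by $\theta$ on $\overline{\mathbb Z\theta}\subset\mathbb T^k$, with $f_i(x)=e(x_i)$. This gives (b). ∎
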